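# Absolute stability with one slope-restricted nonlinearity is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The absolute stability problem asks which linear plants are stable in feedback with every nonlinearity of slope in $[0,1]$. We prove that in discrete time no algorithm decides this. The result holds for one scalar time-invariant nonlinearity and for plants on a single line segment of finite impulse responses of fixed order. The stability region is not semialgebraic, and instability need not be witnessed by a periodic orbit. Finite-gain equilibrium-independent dissipativity is also undecidable, as is convergence of a given momentum method on smooth strongly convex functions of one variable.

## 1. Introduction

Consider the single-input single-output loop
$$y_t=\sum_{k=1}^n g_ku_{t-k},\qquad u_t=\varphi(y_t)+d_t, \tag{1}$$
with state $X_t=(u_{t-1},\dots,u_{t-n})$. Unless stated otherwise, $d=0$. Let $\Phi$ be the set of nondecreasing 1-Lipschitz functions on $\mathbb R$, and let $\Phi_0=\{\varphi\in\Phi:\varphi(0)=0\}$. The plant $g$ is *absolutely stable* if the origin is globally asymptotically stable for every $\varphi\in\Phi_0$.

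Following Simpson-Porco [1], the loop is *equilibrium-independent dissipative* (EID) *with gain $\beta$* if the following holds. Every forced equilibrium $(\bar X,\bar d,\bar y)$ has a nonnegative storage function, vanishing at $\bar X$, whose one-step increase is at most $\beta^2(d-\bar d)^2-(y-\bar y)^2$.

### Previous results

The search for an exact criterion for absolute stability goes back to Lur'e and Postnikov [2]. The paper [1] characterizes EID for a prescribed form of storage function, proves a sufficient equilibrium-independent circle criterion, and proposes applying the theory to optimization algorithms.

Stability for all linear $\varphi$ is not enough, as periodic counterexamples show [3, 4]. For decades the strongest sufficient test used O'Shea–Zames–Falb multipliers [5, 6], and Carrasco conjectured that it is exact (see [7]). Kharitenko and Scherer [8] proved exactness when one quantifies over vector nonlinearities in all dimensions. In 2026, Kharitenko [9] disproved the scalar conjecture with a stronger hierarchy of copositive tests. This left open whether the scalar problem has any exact, terminating test.

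Known impossibility results concern other models. Stability is undecidable for piecewise affine maps with arbitrarily many pieces and for linear systems with arbitrarily many saturations [10, 11]. Recent preprints treat linear model predictive control [12] and polynomial vector fields [13]. For arbitrarily switched linear systems, boundedness is undecidable [14] and the stability region is not semialgebraic [15]. I know of no earlier undecidability result for (1).

### New results

Write $[y]_+=\max(y,0)$.

**Theorem 1.** There are an integer $n$, vectors $g^{(0)},g^{(1)}\in\mathbb Q^n$ and a set $I\subset[0,1]$ such that the plants $g^p=g^{(0)}+pg^{(1)}$, $p\in[0,1]$, have the following properties.

1. If $p\notin I$, then $g^p$ is absolutely stable.
2. If $p\in I$, then the loop with $\varphi(y)=[y+1]_+$ has a bounded trajectory that does not converge, and $g^p$ is not absolutely stable.
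3. The set $I\cap\mathbb Q$ is undecidable. Both $I$ and $[0,1]\setminus I$ accumulate at $0$.
4. We have $\sum_kg^p_k=1-\mu$ for a fixed rational $\mu\in(0,1)$.

**Corollary 2.** Fix these $n$ and $\mu$.

**(a)** Absolute stability of rational plants of order $n$ is recursively enumerable but undecidable. Any effective hierarchy of decidable sufficient tests either misses a stable plant or needs levels that no computable function of the plant bounds.

**(b)** The absolutely stable plants do not form a semialgebraic subset of $\mathbb R^n$. In particular, there is no criterion of Routh–Hurwitz type.

**(c)** Some rational plant is not absolutely stable, although no $\varphi\in\Phi$ gives it a nonconstant periodic trajectory.

**(d)** For the single nonlinearity $\varphi(y)=[y+1]_+$, global asymptotic stability of (1) is undecidable. So is the property of being EID with some finite gain. The state map here is continuous and has only two affine pieces.

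**(e)** Given rationals $a_1,\dots,a_n$ with sum 1, it is undecidable whether the momentum method
$$y_t=\sum_{k=1}^n a_k\bigl(y_{t-k}-f'(y_{t-k})\bigr)$$
converges from all initial points for every 1-smooth, $\mu$-strongly convex $f:\mathbb R\to\mathbb R$.

These results concern exact decisions in discrete time. They do not address approximation of stability margins or finite-dimensional continuous-time plants. The order $n$ is very large, and one fixed constant in the construction is obtained by compactness.

### Idea of the proof

There are two obstacles to encoding a computation in (1). The nonlinearity is chosen by an adversary, and a scalar convolution cannot distinguish one time slot from another.

We build a plant whose only sustained oscillation, over all of $\Phi_0$, is one pulse per period. This pulse acts as a clock: it labels the time slots and forces $\varphi$ to be an exact rectifier on the relevant range. A small perturbation of the plant then places a network of rectified integrators in eight other slots. The clock can survive exactly when that network runs forever without raising an alarm.

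Section 3 constructs the network, Section 4 constructs the clock, and Section 5 joins them.

## 2. Absolute stability and bounded solutions

Let $z$ be the delay, $(zu)_t=u_{t-1}$. Identify $g$ with $\sum g_kz^k$ and put $H=1-g$. A *solution* of $(H,\varphi)$ is a bi-infinite sequence satisfying $u=\varphi(gu)$. We always write
$$y=gu,\qquad v=y-u=-Hu.$$
Along a solution, both $u_t$ and $v_t$ are nondecreasing functions of $y_t$.

We use two facts repeatedly. First, time shifts and the rescalings $(u,\varphi)\mapsto(ru,r\varphi(\cdot/r))$, $r\ne0$, preserve solutions. Second, uniformly bounded sequences have pointwise convergent subsequences, and $\Phi_0$ is compact under locally uniform convergence. Limits of solutions are taken in this sense, along subsequences.

**Lemma 3.** The following are equivalent.

1. The plant $g$ is absolutely stable.
2. No $\varphi\in\Phi_0$ admits a nonzero bounded solution.
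3. For some $T$, all trajectories for all $\varphi\in\Phi_0$ satisfy $|X_T|\le|X_0|/2$.

If they hold, then for every $\varphi\in\Phi$ and constant $d$ the loop has a globally exponentially stable equilibrium. Moreover, it is EID with a gain independent of $\varphi$.

*Proof.* Clearly (3) implies (1). Global asymptotic stability of a continuous map gives uniform convergence on compact sets, so (1) implies (2).

Assume (2), and put $|u|_\rho=\sup_t\rho^t|u_t|$. There are $\rho>1$ and $C\ge1$ such that
$$|u|_\rho\le C|u-\varphi(gu)|_\rho\quad\text{whenever }\varphi\in\Phi_0,\ |u|_\rho<\infty. \tag{2}$$
Otherwise there are $\rho_i\downarrow1$ and sequences of $\rho_i$-norm 1 whose residuals tend to zero in that norm. Shift and rescale them so that also $|u_0|\ge1/2$. A limit is a nonzero bounded solution, which is excluded.

We now use a homotopy, as in [16]. Let $|\cdot|_{\rho,T}$ denote the supremum over $t\le T$. Call $r\in[0,1]$ *safe* if
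$$|u|_{\rho,T}\le C|u-r\varphi(gu)|_{\rho,T}$$
for all $T$, all $\varphi\in\Phi_0$ and all $u$ vanishing in the far past. The value 0 is safe.

Suppose $r$ is safe and $r'\in[0,1]$ satisfies $2C|r'-r|\sum\rho^k|g_k|\le1$. Then the inequality holds for $r'$ with constant $2C$. Redefine $u$ after time $T$ by the recursion $u=r'\varphi(gu)$. The new sequence has finite $\rho$-norm, so inequality (2) restores the constant $C$. Thus $r'$ is safe, and hence 1 is safe. Applying this to a trajectory extended by zero into the past gives uniform exponential decay, which proves (3).

Finally, $g(1)<1$, since otherwise a linear $\varphi$ has a nonzero constant solution. So every $\varphi\in\Phi$ and constant $d$ give an equilibrium. Translating it to zero puts $\varphi$ in $\Phi_0$. By (3) and the Lipschitz bound,
$$|X_{t+T}|\le\tfrac12|X_t|+C_1\sum_{k=0}^{T-1}|d_{t+k}|.$$
Hence $\sum y_t^2\le C_2|X_0|^2+\beta^2\sum d_t^2$ on every finite horizon, with uniform constants. The available storage $\sup\sum(y_t^2-\beta^2d_t^2)$, taken over inputs and horizons, proves EID. ∎

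## 3. An undecidable problem for weakly coupled integrators

A Turing machine is *immortal* if some configuration, with arbitrary state and arbitrary infinite tape contents, has an infinite run. Hooper [17] proved that immortality is undecidable. Its use for stability questions follows [10, 11], and the stack encoding below is standard [18]. We need a version with one parameter.

**Lemma 4.** There are a rational $D\times D$ matrix $A$ with zero diagonal and rational vectors $a^0,a^1$ and $\bar q\ge0$ with the following property. Let $I$ be the set of $p\in[0,1]$ for which
$$q(m+1)=[Aq(m)+a^0+pa^1]_+,\qquad q(m)\le\bar q, \tag{3}$$
has a bi-infinite orbit. Then $I$ satisfies statement 3 of Theorem 1.

*Proof.* *A fixed interpreter.* Consider a machine with finite control and finitely many stacks of infinite binary words: two data stacks, a program stack and some work stacks. An ordinary instruction reads the top bits, pushes or pops, and changes the control state. One extra instruction, *reload*, resets the control and work stacks and sets the program stack to $w000\ldots$. It leaves the data stacks unchanged.

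Program this machine, once and for all, as a universal interpreter. When $w=0^j1\langle M\rangle$, it skips the zeros and reads the description of the Turing machine $M$. It then performs one step of $M$ on the data stacks and reloads, or halts if $M$ halts.

Code the states and symbols of $M$ by blocks of equal length, reading unused blocks as a default value. Then every pair of data words represents a configuration. A step of $M$ inspects boundedly many data bits, so a round takes at most $j+K(M)$ instructions, with $K(M)$ computable. Choose any $j$ with $3^j\ge j+K(M)$, and put
$$p=\sum_i2w_i3^{-i}\in(0,3^{-j}].$$

*A piecewise affine map.* Represent control states by distinct rationals in $[0,1]$. Represent a stack by $s\in[0,1]$, with top bit 0 on $[0,\frac13]$ and top bit 1 on $[\frac23,1]$. Popping $b$ is $s\mapsto3s-2b$, and pushing $b$ is $s\mapsto(s+2b)/3$. Any $s$ represents the word obtained by popping as long as possible and then padding with zeros. Reloading sets the program coordinate to $p$.

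Add a timer, restricted to $[0,1]$, which increases by $p$ at ordinary instructions and is reset to 0 by a reload. We obtain a map on a fixed finite union of disjoint compact rational boxes $B$. On each box it is given by a map $f_B$ that is nonnegative there and jointly affine in the state and $p$.

If $M$ is immortal, the map has an infinite orbit in the boxes. Conversely, the timer forces any such orbit to reload, after which it simulates $M$ forever. By compactness, an infinite orbit exists exactly when a bi-infinite one does.

*A rectifier network.* Use a ring of three layers. The first holds the state $s$. The second holds a copy of $s$ and the rectified distances from its coordinates to the endpoints defining the boxes. Sums of these give the $\ell^1$ distances $\operatorname{dist}(s,B)$. The third holds
$$[f_B(s)-K\operatorname{dist}(s,B)\mathbf 1]_+\quad\text{and}\quad \iota_B=[1-K\operatorname{dist}(s,B)]_+ .$$
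The first layer receives the sum over $B$ of the first expressions. It also has one extra unit, $[1-\sum_B\iota_B]_+$.

For large fixed $K$, the extra unit vanishes exactly when $s$ lies in a box, and then the ring computes the map. Let $\bar q$ be zero on that unit and large elsewhere. Orbits of (3) now correspond to three interleaved orbits of the map in the boxes.

Thus $p\in I$ exactly when $M$ is immortal. Letting $j\to\infty$ for one mortal and one immortal machine proves the accumulation statement. ∎

For a polynomial put $\|P\|=\sum_k(1+k)|P_k|$. For a matrix of polynomials, sum over the entries. An *integrator network* $(F,b)$ has eight neurons, indexed by $4\le j\le11$ for later convenience:
$$x_j(\tau)=[x_j(\tau-1)+(Fx)_j(\tau-1)+b_j]_+ . \tag{4}$$
Here $F$ is a matrix of polynomials in the unit delay. Neurons $8,\dots,11$ are *alarms*. A *quiet orbit* is a bi-infinite orbit on which the alarms vanish.

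**Lemma 5.** For every $\varepsilon>0$ there is a network $(F_p,b)$ with rational data, affine in $p$, such that $\|F_p\|<\varepsilon$ on $[0,1]$. For $p\notin I$ it has no quiet orbit. For $p\in I$ it has a quiet orbit bounded by a constant independent of $p$.

*Proof.* The zero sequence solves an alarm's equation exactly when its input is never positive. By scaling their inputs, we can therefore use the alarms to impose four affine inequalities at arbitrarily small cost in $\|F\|$. Call the other four neurons $o_1,o_2,c,x$.

Fix a small rational $\eta>0$ and a large integer $L$. Put $\rho=1+\eta$ and $T=3L\,2^{D+1}$. Choose a rational $h$ with $0<2h<\eta(1-\cos(2\pi/T))$.

*An oscillator.* Approximate the sequence
$$\bigl(2+\cos(2\pi(\tau+1)/T),\ 2+\sin(2\pi(\tau+1)/T)\bigr)$$
by a positive rational $T$-periodic sequence $\bar o$. Approximate rotation by $2\pi/T$ by a rational matrix $\Omega$. We can arrange that
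$$\eta(\bar o_1(-1)-\bar o_1(\tau))>2h\quad\text{for }\tau\not\equiv-1\pmod T,$$
and that the residual $r(\tau)=\bar o(\tau)-2\mathbf 1-\Omega(\bar o(\tau-1)-2\mathbf 1)$ is as small as we wish.

For a $T$-periodic sequence $f$, define
$$f[c](\tau)=h^{-1}\sum_{k=1}^Tf(k)c(\tau-k).$$
The spike train $\bar c=h1_{T\mathbb Z}$ satisfies $f[\bar c]=f$.

*Windows.* For $1\le i\le D$, put $t_i=3L\,2^i$ and call $[t_i,t_i+L]+T\mathbb Z$ window $i$. Put $\ell_{ij}=T+t_i-t_j-L$. Define $T$-periodic sequences $U$ and $B$ by
$$U(t_i+k)=\rho^k\bar q_i,\qquad B(t_i+k)=1_{k=0}\,(a^0_i+pa^1_i)\qquad(0\le k\le L).$$
Outside the windows put $U=0$ and $B=-K$, with $K$ large.

For a small rational $\chi>0$, the network is
$$\begin{aligned}
o(\tau)&=[2\mathbf 1+\Omega(o(\tau-1)-2\mathbf 1)+r[c](\tau)]_+,\\
c(\tau)&=[c(\tau-1)+\eta(o_1(\tau-1)-\bar o_1(-1))+h]_+,\\
x(\tau)&=\Bigl[\rho x(\tau-1)+\rho^{-L}\sum_{i\ne j}A_{ij}x(\tau-\ell_{ij})+\chi B[c](\tau)\Bigr]_+ .
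\end{aligned}$$
The alarms impose
$$\sum_{k=1}^Tc(\tau-k)=h,\qquad o_1\le\bar o_1[c],\qquad x\le\chi U[c],$$
where the equality uses two alarms. Choose $\eta$, $L$, $h$, the approximations, $K$, $\chi$ and the alarm scales in that order. Since $T\rho^{-L}\to0$ as $L\to\infty$, we can make $\|F_p\|<\varepsilon$.

*The spike train is forced.* The pair $(\bar o,\bar c)$ satisfies its equations and constraints. Conversely, on a quiet orbit $c$ is nonnegative and $T$-periodic, with sum $h$ over a period. The argument of its bracket is at most $f[c](\tau)$, where
$$f(k)=\bar c(k-1)+\eta(\bar o_1(k-1)-\bar o_1(-1))+h.$$
Here $f(0)=h$, and $f(k)<0$ for $k\not\equiv0$. If $c(\tau)>0$, then
$$c(\tau)\le c(\tau)+h^{-1}\sum_{k=1}^{T-1}f(k)c(\tau-k),$$
so all other samples in the period vanish. After a shift, $c=\bar c$.

*The computation.* The last constraint now forces $x=0$ outside the windows. Suppose that $\tau=mT+t_{i'}+k$, with $0\le k\le L$, and that $\tau-\ell_{ij}$ lies in window $j'$. Reduction modulo $3L$ gives $k=0$. We then get $2^{i'}-2^{j'}=2^i-2^j$, so $(i',j')=(i,j)$.

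Inside the windows, the equation and constraint for $x$ therefore say exactly that
$$x(mT+t_i+k)=\chi\rho^kq_i(m)$$
for an orbit $q$ of (3). Outside the windows, the equation holds for every such $x$ when $K$ is large. This proves both directions and the uniform bound. ∎

## 4. A plant with exactly one oscillation

### 4.1 Construction

Put
$$R=3^8,\quad N=3R,\quad \zeta=z^R,\quad\lambda=z^N,\quad\Delta=1-\lambda.$$
*Slot* $k$ consists of the times congruent to $k$ modulo $N$. *Frame* $\tau$ consists of the times $N\tau,\dots,N\tau+N-1$. Thus $\lambda$ delays by one frame. Let $e$ be the indicator of slot 0.

Let $s_j=2^j-1$ for $0\le j\le11$, and let $S=\{s_0,\dots,s_{11}\}$. The differences $s_j-s_k$, $j\ne k$, are distinct and have absolute value below $R/2$. For a small rational $\xi>0$, put
$$\sigma_j=\xi^{s_j},\qquad\gamma=\xi^R,\qquad\alpha=\xi^{7R}.$$

If $u$ is supported on the slots in $S$, write $u_{N\tau+s_j}=\sigma_jx_j(\tau)$. For $r\in S\cup\{R\}$, the sequence $\tau\mapsto(Hu)_{N\tau+r}$ is a linear form in $x_0,\dots,x_{11}$, with coefficients polynomial in $\lambda$. Call it *row $r$* of $H$.

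The $x_k$ term of row $r$ is determined by the terms of $H$ with exponent congruent to $r-s_k$ modulo $N$. These residues are all distinct, except that the diagonal terms, those with $r=s_k$, share residue 0. So, if $M=\sum_kM^k(\lambda)x_k$ has no diagonal term for $r$, adding
$$\langle M\rangle_r=\sum_k\sigma_k^{-1}z^{r-s_k}M^k(\lambda)$$
to $H$ adds $M$ to row $r$ and changes no other row.

Let $\ell_1,\ell_2,\ell_3$ be the Lagrange polynomials for the nodes $1,2,3$. Define
$$\begin{aligned}
M_a&=\Delta x_a+\gamma\lambda\sum_{k=1}^{11}(a-k)^2x_k&&(a=1,2,3),\\
M_j&=\Delta x_j+\sum_{a=1}^3\ell_a(j)M_a&&(4\le j\le11),\\
M_0&=\Delta x_0+\alpha\lambda E,&&E=M_1+M_2+M_3.
\end{aligned}$$
Since $\sum_a\ell_a(j)(a-k)^2=(j-k)^2$, the diagonal term of every $M_j$ is $\Delta x_j$.

Group the residues modulo $N$ into pairs $\{k,R-k\}$. The only singleton is $\{2R\}$. Discard it, the pair $\{0,R\}$, and the pairs containing a difference $s_j-s_k$. Let $\mathcal K\subset\{1,\dots,N-1\}$ contain one member of each remaining pair. Put
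$$\begin{aligned}
P&=\sum_{j=0}^{11}\sigma_j\langle M_j-\Delta x_j\rangle_{s_j}+\sum_{k\in\mathcal K}\xi^{2R+k}z^k,\\
H_b&=\Delta\bigl(1-\tfrac34\zeta+\tfrac14\zeta^2\bigr)+\tfrac14\zeta^2,\\
H_0&=H_b+P+\zeta(3\lambda^2-2\lambda^3)P(1/z).
\end{aligned}$$
The exponents in $P$ lie in $[1,2N]$, and its coefficients are $O(\xi)$. Hence $H_0$ is a polynomial with $H_0(0)=1$. Its last summand affects no row. Row $s_j$ of $H_0$ is $\sigma_jM_j$, and row $R$ is $-\frac34\Delta x_0$.

Let $w=H_0e$, viewed as a function on $\mathbb Z_N$. Then $w_k=w_{R-k}$. Up to this symmetry, its nonzero values are:

| Residue | Value |
|---|---|
| $2R$ | $1/4$ |
| $s_j-s_k$, with $j\ne k$ and $j,k\ge1$ | $(j-k)^2\xi^{R+s_j-s_k}$ |
| $k\in\mathcal K$ | $\xi^{2R+k}$ |
| $-s_k$, with $k\ge1$ | $\xi^{8R-s_k}\sum_{a=1}^3(a-k)^2$ |

The powers of $\xi$ in the table are all different. For small $\xi$ we therefore have:

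- **(W1)** The function $w$ is nonnegative, has maximum $w_{2R}$, and has zero set $Z=S\cup(R-S)$.
- **(W2)** We have $w_k+w_{-k}>0$ for $k\ne0$, and $w_{-k}\ge\xi^{5R}$ for $k\in R-S$.
- **(W3)** If $0<w_k\le w_l$ and $l\notin\{k,R-k\}$, then $w_k\le w_l/(10N)$.

Also $\mu:=H_0(1)=\frac14+O(\xi)$ lies in $(0,1)$.

On the unit circle, direct expansion gives
$$\operatorname{Re}[(1-\zeta^{-1})H_b]=\tfrac12|\Delta|^2\bigl((1-\operatorname{Re}\zeta)^2+\tfrac14\bigr).$$
The function $(1-\zeta^{-1})(P+\zeta P(1/z))$ is purely imaginary there, and $3\lambda^2-2\lambda^3-1=-\Delta^2(1+2\lambda)$. So $\operatorname{Re}[(1-\zeta^{-1})H_0]/|\Delta|^2$ is a trigonometric polynomial bounded below by $\frac18-O(\xi)$. By the Fejér–Riesz theorem,
$$\operatorname{Re}[(1-\zeta^{-1})H_0]=|\Delta G|^2 \tag{5}$$
for a real polynomial $G$ with no zero in the closed unit disc. This is a non-strict O'Shea–Zames–Falb inequality. We next determine its equality cases.

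### 4.2 Uniqueness of the oscillation

**Lemma 6.** Let $u:\mathbb Z_N\to\mathbb R$ be nonconstant, and let $v=-w*u$. Suppose that all the points $(u_t,v_t)$ and $(u_{t-R},v_t)$ lie in one monotone subset of $\mathbb R^2$. Then $u$ is constant except at one point.

*Proof.* Normalize so that $\min u=0$ and $\max u=1$. In this proof, multiply $w$ and $v$ by 4, so that $w_{2R}=1$.

*Step 1: the monotone relation has one corner.* Regard each set $\{t,t+R,t+2R\}$ as a triangle, and attach $v_t$ to the edge $\{t-R,t\}$. If the vertex opposite an edge $f$ has value $o$, then (W3) gives
$$-o-0.1\le v(f)\le-o. \tag{6}$$
Monotonicity says that
$$\max_fu>\min_{f'}u\quad\Longrightarrow\quad v(f)\ge v(f'). \tag{7}$$

Take a triangle with values $1\ge q\ge r$ and a triangle with values $p'\ge q'\ge0$. Comparing the edges with values $(1,r)$ and $(p',0)$ gives $q\le q'+0.1$. Replacing $u$ by $1-u$ if necessary, we may assume $q\le0.55$.

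By (7), the two edges at the top vertex have a common value $-\theta$. By (6), $\theta\le r+0.1\le0.65$, while the third edge has $v\le-1$. So (7) forces $q=r$. It also gives:

(∗) Every edge with an endpoint of value greater than $r$ has $v\ge-\theta$.

Suppose $r>0$. Comparison with the third edge shows that both edges at the minimum vertex have $v\le-1$. Then $p',q'\ge0.9$ by (6), which contradicts (∗). Thus $r=0$ and $\theta\le0.1$.

Let $J$ be the support of $u$. By (∗) and (6),
$$u_i>0.1\quad\Longrightarrow\quad i+R\notin J\ \text{ and }\ i-R\notin J. \tag{8}$$
In particular, no edge has both endpoints equal to 1. So (7) gives $v\le-\theta$ on every edge, with equality on edges meeting $J$. The edges at $i$ carry $v_i$ and $v_{i+R}$. Using $w_k=w_{R-k}$, we obtain
$$\sum_kw_ku_{i-k}=\sum_kw_ku_{i+k}=\theta\qquad(i\in J). \tag{9}$$

*Step 2: the support is one point.* Suppose $|J|\ge2$. Call $i$ *heavy* if $u_i\ge1/4$. For heavy $i$, let
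$$m_i=\max\{w_k:i-k\in J\text{ or }i+k\in J\}.$$
This is positive by (W2). Equation (9) at $i$ gives $\theta\le Nm_i$. At the point $i\pm k$ attaining the maximum, it gives $\theta\ge m_iu_i$. Thus $\theta/N\le m_i\le4\theta$.

By (W3), all the $m_i$ equal one value $m=w_k=w_{R-k}$. We have $k\ne2R$ by (8), and $\theta\ge m$ because $\max u=1$. The smaller weights contribute at most $m/10$ to either sum in (9). Therefore every heavy $i$ satisfies
$$u_{i-k}+u_{i+k-R}\ge0.9,\qquad u_{i+k}+u_{i-k+R}\ge0.9.$$

Fix a heavy $i_0$. By the first inequality, after exchanging $k$ and $R-k$ if necessary, $i_0-k$ is heavy. Whenever $i$ and $i-k$ are heavy, (8) and the second inequality show that $i+k$ is heavy. Hence all of $i_0+k\mathbb Z$ is heavy.

Now $k\ne0$, and $N$ is a power of 3, so the subgroup $k\mathbb Z$ contains $R$. This contradicts (8). ∎

### 4.3 A storage function

For $\varphi\in\Phi_0$, the pairs $(\varphi(y),y-\varphi(y))$ form the graph of $\partial\Psi$ for a closed convex function $\Psi\ge0$ with $\Psi(0)=0$. Fenchel's equality gives
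$$\Psi(\varphi(y))=\psi_\varphi(y):=y\varphi(y)-\tfrac12\varphi(y)^2-\int_0^y\varphi,$$
which is jointly continuous in $(\varphi,y)$.

By (5), there is a quadratic form $Q_t$ in finitely many of $u_t,u_{t-1},\dots$ such that every sequence satisfies
$$(u_t-u_{t-R})(H_0u)_t=(\Delta Gu)_t^2+Q_t-Q_{t-1}. \tag{10}$$
Indeed, the left side and the square have the same symbol, and each difference $u_{t-i}u_{t-i-k}-u_tu_{t-k}$ telescopes. Define
$$V_t=Q_t+\sum_{i=0}^{R-1}\psi_\varphi(y_{t-i}).$$
Rescaling by $r$ multiplies $V$ by $r^2$.

**Lemma 7.** There is $c>0$ with the following property. Along every bounded solution of $(H_0,\varphi)$ with $\varphi\in\Phi_0$, the sequence $V_t$ is nonincreasing. If it is constant for $t\le t_0$, then $u=az^ie$ for some $a\in\mathbb R$ and $i\in\mathbb Z_N$, and $V\equiv ca^2$.

*Proof.* Equation (10) gives
$$V_{t-1}-V_t=(\Delta Gu)_t^2+\bigl[\Psi(u_{t-R})-\Psi(u_t)-v_t(u_{t-R}-u_t)\bigr].$$
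The bracket is a Bregman divergence. It is nonnegative, and it vanishes only if $v_t\in\partial\Psi(u_{t-R})$.

Suppose $V$ is constant for $t\le t_0$. Since $1/G$ has an absolutely summable power series, $\Delta u=0$ on that half-line. Uniqueness of forward trajectories makes $u$ periodic with period $N$ everywhere. Lemma 6 gives $u=u_*+az^ie$, where $u_*$ is a constant and $a=0$ is allowed.

At time $i+R$ we have $(u,v)=(u_*,-\mu u_*)$. Since $uv\ge0$, it follows that $u_*=0$. Now $u_tv_t=0$ for all $t$, so $0\le\Psi(u_t)\le u_tv_t=0$. Hence $V=ca^2$, where $c=Q_t(e)$ is independent of $t$ by (10).

To see that $c>0$, let $\tilde e$ be $e$ with its pulses at positive times deleted. Summing (10) for $\tilde e$ over $t>R$ gives
$$c=\sum_{t>R}(\Delta G\tilde e)_t^2\ge G(0)^2>0.\qquad∎$$

## 5. Placing a network in the plant

Let $(F,b)$ be an integrator network. Take $0<\varepsilon<\alpha$ and positive numbers $\nu_1,\nu_2,\nu_3,\delta$. Put $\nu=\nu_1+\nu_2+\nu_3$, and assume $\delta\nu<1$.

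For $a\le3$, put $M'_a=M_a$ and $b_a=0$. For $j\ge4$, put
$$M'_j=M_j-\lambda(Fx)_j+\frac{F_{jj}(\lambda)}{\gamma(j-1)^2}M_1,\qquad
\nu_j=\sum_{a=1}^3\ell_a(j)\nu_a+\frac{F_{jj}(1)}{\gamma(j-1)^2}\nu_1 .$$
The multiple of $M_1$ cancels the diagonal term introduced by $F$.

Write $Y=x_8+\dots+x_{11}$. Add terms $\langle\cdot\rangle_r$ to $H_0$ so that the rows become
$$\begin{aligned}
\text{row }0:\quad&\Delta x_0+\alpha\lambda E+\varepsilon\lambda Y,\\
\text{row }R:\quad&-\tfrac34\Delta x_0+\varepsilon\lambda E+\delta(\alpha-\varepsilon)\nu x_0,\\
\text{row }s_j:\quad&\sigma_jM'_j+\delta\bigl(\alpha\nu-\sigma_j(\nu_j+b_j)\bigr)x_0\qquad(j\ge1).
\end{aligned}\tag{11}$$
Finally, add the multiple of $z^{2R}$ that makes the value at $z=1$ equal to $\mu$. This changes no row. Call the result $H$.

All added terms have positive exponent, so $H(0)=1$. Moreover,
$$\|H-H_0\|\le C_1(\varepsilon+\|F\|)+C_2\delta, \tag{12}$$
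where $C_1$ depends only on $\xi$, and $C_2$ does not depend on $\delta$.

We will use one calculation in both directions. Suppose that
$$x_0\text{ is a positive constant},\qquad Y=0,\qquad M_a=\delta\nu_ax_0\quad(a=1,2,3). \tag{13}$$
Put $\theta=\delta\alpha\nu x_0$. Then rows $0,R,s_1,s_2,s_3$ all equal $\theta$, and
$$\text{row }s_j-\theta=\sigma_j\bigl(\Delta x_j-\lambda(Fx)_j-\delta x_0b_j\bigr)\qquad(j\ge4). \tag{14}$$
Consider the complementarity conditions
$$u\ge0,\qquad Hu\ge\theta,\qquad u\,(Hu-\theta)=0. \tag{15}$$
By (14), they hold in slots $s_4,\dots,s_{11}$ exactly when $(x_4,\dots,x_{11})/(\delta x_0)$ solves (4). They hold in all slots exactly when $u=[gu+\theta]_+$.

### 5.1 A quiet orbit sustains an oscillation

**Lemma 8.** Fix $\varepsilon$ and a network from Lemma 5, with $\varepsilon+\sup_p\|F_p\|$ small. There are positive rationals $\nu_1,\nu_2,\nu_3$ such that the following holds for all sufficiently small $\delta$ and all $p\in I$. The pair $(H,[\,\cdot+1]_+)$ has a bounded solution that does not converge as $t\to\infty$.

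*Proof.* The symmetric matrix $A_3=((a-k)^2)_{1\le a,k\le3}$ has determinant 8. Since $\gamma$ is small, $\mathrm{Id}-\gamma A_3$ has no eigenvalue of modulus 1. Hence $\Delta+\gamma\lambda A_3$ has a bounded inverse on $\ell^\infty(\mathbb Z)^3$.

Choose $(\nu_1,\nu_2,\nu_3)=K\gamma A_3\mathbf 1$. Given a bounded quiet orbit $(x_4,\dots,x_{11})$, the equations $M_a=\nu_a$ have a bounded solution $(x_1,x_2,x_3)$. Its distance from $K\mathbf 1$ is bounded independently of $K$ and $p$. Fix a rational $K$ large enough to make this solution nonnegative.

Multiply $x_1,\dots,x_{11}$ by $\delta$ and set $x_0=1$. Then (13) holds, so (15) holds in the slots $S\cup\{R\}$.

In any other slot $k$, we have $u=0$ and $Hu=(He)_k+O(\delta)$. If $k\notin Z$, then $(He)_k\ge w_k/2$ by (12). Otherwise $k=R-s_j$ with $j\ge1$, and
$$(He)_k=\varepsilon\gamma\sigma_j^{-1}\sum_{a=1}^3(a-j)^2>0.$$
Since $\theta=O(\delta)$, conditions (15) hold everywhere for small $\delta$, uniformly in $p$.

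Thus $u/\theta$ is a solution for $\varphi(y)=[y+1]_+$. It equals $1/\theta$ in slot 0 and zero in slot $R$. ∎

### 5.2 Every oscillation yields a quiet orbit

**Lemma 9.** Fix $\xi$ sufficiently small. There is $\varepsilon_0>0$, independent of the network and of the other parameters, with the following property. Suppose $\varepsilon<\varepsilon_0$ and $\|H-H_0\|<\varepsilon_0$. If $(H,\varphi)$ has a nonzero bounded solution for some $\varphi\in\Phi_0$, then $(F,b)$ has a quiet orbit.

*Proof.* Write $u^k(\tau)=u_{N\tau+k}$ for $0\le k<N$, and similarly for $v$ and $y$.

Let $y^\circ=e-w$. It equals 1 in slot 0, vanishes on $Z\setminus\{0\}$, and is negative elsewhere. Its unique minimum is in slot $2R$. Let $\eta$ be one third of the smallest gap between distinct values of $y^\circ$. Call frame $\tau$ *good* if
$$|y^k(\tau)-y^\circ_k|\le\eta\quad\text{for all }k.$$
A good frame preserves every strict inequality between entries of $y^\circ$.

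**Step 1: a linear Lyapunov function on good frames.** Put $\Gamma=\sum_{a=1}^3\sigma_a^{-1}$. Since $\alpha\Gamma<1$, the number $\kappa=(\alpha-\varepsilon)/(1-\alpha\Gamma)$ is positive. Define
$$C=v^0-v^R+\kappa\sum_{a=1}^3\frac{v^0-v^{s_a}}{\sigma_a}.$$
In a good frame $y^0$ is the largest entry, so every difference here is nonnegative.

Substituting $v=-Hu$ gives $C=\sum_kC_k(\lambda)u^k$ for polynomials $C_k$. Put
$$c_k=C_k(1),\qquad\Lambda=\sum_k\frac{c_k-C_k(\lambda)}{1-\lambda}u^k .$$
Constant signals give $C=0$, so $\sum_kc_k=0$. By definition,
$$\Lambda(\tau)-\Lambda(\tau-1)=\sum_kc_ku^k(\tau)-C(\tau). \tag{16}$$

We determine the signs of the $c_k$. On $N$-periodic signals supported on $S$, the rows (11) give
$$\begin{aligned}
v^0-v^R&=-(\alpha-\varepsilon)(E-\delta\nu x_0)-\varepsilon Y,\\
\sum_a\frac{v^0-v^{s_a}}{\sigma_a}&=(1-\alpha\Gamma)(E-\delta\nu x_0)-\Gamma\varepsilon Y.
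\end{aligned}$$
So $C=-\varepsilon(1+\kappa\Gamma)Y$ on these signals. Thus $c_k<0$ on the four alarm slots, and $c_k=0$ on the rest of $S$.

For the other slots, first take $H=H_0$ and $\varepsilon=0$. Then
$$c_k=w_{R-k}-w_{-k}+\kappa\sum_a\frac{w_{s_a-k}-w_{-k}}{\sigma_a}=w_k-w_{-k}+O(\xi^{6R}).$$
For small $\xi$, the table and (W2) give
$$c_k<0\quad(k\in R-S),\qquad c_{2R}>\sum_{k\notin Z,\ k\ne2R}|c_k|. \tag{17}$$
Fix such a $\xi$. These strict inequalities persist when $\varepsilon_0$ is small.

In a good frame, let $u_*=\max_{k\notin Z}u^k$. Then $u^k\ge u_*$ on $Z$, and $u^{2R}\le u^k\le u_*$ outside $Z$. The signs just found give
$$\sum_kc_ku^k=\sum_kc_k(u^k-u_*)\le0.$$
By (16), $\Lambda$ does not increase across a good frame. If it stays constant, then in that frame
$$u^k=u_*\ \text{ outside }S\text{ and on the alarm slots},\qquad v^0=v^R=v^{s_1}=v^{s_2}=v^{s_3}. \tag{18}$$

As $\|H-H_0\|$ and $\varepsilon$ tend to zero, the coefficients of $\Lambda$ converge in $\ell^1$ to those of the functional $\Lambda_0$ belonging to $H_0$. This is the purpose of the weight $1+k$ in the norm. For $H_0$ we have $C_0=-(\frac74+\kappa\Gamma)\Delta$, so $\Lambda_0(e)>0$.

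**Step 2: some bounded solution has only good frames in its past.** We claim this holds for small $\varepsilon_0$, after a shift and a rescaling of the given solution.

Suppose not. Take a sequence of counterexamples with $\|H-H_0\|\to0$ and $\varepsilon\to0$, normalized by $\sup|u|=1$. Evaluate the fixed functional $V$ of Section 4.3 on these solutions. Along a subsequence, $\sup_tV_t$ tends to a number $m$. Every limit of shifts of the solutions is a bounded solution for $H_0$ with $V\le m$.

We have $m>0$. Indeed, one such limit $\bar u$ is nonzero. Limits of its forward shifts have constant $V$, so Lemma 7 shows that $V\ge0$ along $\bar u$. If $m\le0$, then $V\equiv0$ along $\bar u$, and Lemma 7 gives $\bar u=0$.

Rescale so that $m=c$, and shift each solution so that $V_0\to c$. In the limit, $V$ is nonincreasing and attains its maximum at time 0. It is therefore constant in the past, and by Lemma 7 the limit is $\pm z^ie$. After a further fixed shift and sign change, the solutions converge pointwise to $e$.

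By assumption, each solution has a last frame $\tau_*\le0$ that is not good. The convergence to $e$ gives $\tau_*\to-\infty$. By Step 1,
$$\Lambda(\tau)\ge\Lambda(0)\quad(\tau_*\le\tau\le0),\qquad\text{and}\qquad \Lambda(0)\to\Lambda_0(e).$$
Shift frame $\tau_*$ to position 0 and take a limit $\bar u$. It is a solution for $H_0$ with these properties:

- Its frame 0 is at distance at least $\eta$ from $y^\circ$.
- All later frames are good.
- It satisfies $\Lambda_0(\tau)\ge\Lambda_0(e)$ for $\tau\ge0$, and $V\le c$ at all times.

Take a limit of forward shifts of $\bar u$ by whole frames. By Lemma 7 it equals $az^ie$. Its frames are good, so its output has its unique maximum in slot 0 and its unique minimum in slot $2R$. In particular $a\ne0$. If $a<0$, we would need both $i\equiv2R$ and $i+2R\equiv0$ modulo $3R$, which is impossible. Hence $a>0$ and $i=0$.

The bound on $\Lambda_0$ gives $a\ge1$, and the bound on $V$ gives $a\le1$. So along $\bar u$, the nonincreasing sequence $V\le c$ tends to $c$ and must be constant. Lemma 7 makes $\bar u$ periodic, and hence $\bar u=e$. This contradicts the first listed property and proves the claim.

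**Step 3: extracting the quiet orbit.** Along the solution from Step 2, $\Lambda$ is bounded and monotone in the past. Take a limit of shifts into the far past by whole frames. We obtain a bounded solution for $H$ on which every frame is good and $\Lambda$ is constant. So (18) holds in every frame.

In each frame, $\varphi$ is therefore constant on $[y^{2R},y^R]$ and has slope 1 on $[y^R,y^0]$. We have $y^{2R}<-\eta$, $|y^R|\le\eta$ and $y^0>\eta$. Hence the corner $y^R=y_*$ and the value $u_*$ are the same in all frames. On the whole range of the solution,
$$\varphi(y)=u_*+[y-y_*]_+.$$

Replace $u$ by $u-u_*$. The new sequence is supported on $S$, has $x_0>0$ and $Y=0$, and satisfies (15) for some constant $\theta$. By (18), rows $0,s_1,s_2,s_3$ equal $\theta$.

Put $\chi=\theta-\delta\alpha\nu x_0$. Rows $s_1,s_2,s_3$ give
$$M_a=\delta\nu_ax_0+\chi/\sigma_a.$$
Row 0 then gives $\Delta x_0=(1-\alpha\Gamma)\lambda\chi$. Equivalently,
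$$\chi(\tau)=\bigl(1-\delta\alpha\nu(1-\alpha\Gamma)\bigr)\chi(\tau-1).$$
The factor lies in $(0,1)$, and $\chi$ is bounded on $\mathbb Z$, so $\chi=0$. Thus (13) holds with $\theta=\delta\alpha\nu x_0$. By (14) and (15), $(x_4,\dots,x_{11})/(\delta x_0)$ is a quiet orbit. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Make the following choices in order.

1. Fix a rational $\xi$, and then $\varepsilon_0$, as in Lemma 9.
2. Choose a rational $\varepsilon<\min(\alpha,\varepsilon_0)$ and a network from Lemma 5. Take them small enough that Lemma 8 applies and $C_1(\varepsilon+\|F_p\|)<\varepsilon_0/2$.
3. Choose $\nu_1,\nu_2,\nu_3$ by Lemma 8.
4. Choose a rational $\delta$ small enough for Lemma 8, with $\delta\nu<1$ and $\|H-H_0\|<\varepsilon_0$ for all $p\in[0,1]$.

The polynomial $g^p=1-H$ has no constant term, has bounded degree, and is affine in $p$ with rational coefficients. It satisfies $g^p(1)=1-\mu$.

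If $p\notin I$, Lemmas 5, 9 and 3 show that $g^p$ is absolutely stable. If $p\in I$, Lemma 8 gives the nonconvergent trajectory, and the last part of Lemma 3 rules out absolute stability. Statement 3 is Lemma 4. ∎

**Proof of Corollary 2.** Finitely many points $(y_t,u_t)$ lie on the graph of some $\varphi\in\Phi$ exactly when
$$(u_t-u_s)(y_t-y_s-u_t+u_s)\ge0\quad\text{for all }s,t.$$
Sufficiency follows by linear interpolation. For $\Phi_0$, include the point $(0,0)$. Tarski's decision procedure for the real field therefore decides condition 3 of Lemma 3 for each $T$. For each period, it also decides whether some $\varphi\in\Phi$ gives a nonconstant periodic trajectory.

**(a)** Searching over $T$ proves recursive enumerability. Theorem 1 proves undecidability. A complete hierarchy with a computable bound on the required level would be a decision procedure.

**(b)** A semialgebraic subset of a line is a finite union of points and intervals. It and its complement cannot both accumulate at 0 from the right.

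**(c)** Suppose that every $g^p$ with $p\in I\cap\mathbb Q$ had a nonconstant periodic trajectory for some $\varphi\in\Phi$. Running the searches over $T$ and over periods in parallel would then decide $I\cap\mathbb Q$.

**(d)** If $p\notin I$, both properties hold by Lemma 3. If $p\in I$, the nonconvergent trajectory excludes global asymptotic stability. It also excludes EID with finite gain: since $g(1)<1$, there is an equilibrium with $\bar d=0$, and the dissipation inequality would make $y-\bar y$ square summable.

**(e)** Take $a_k=g^p_k/(1-\mu)$. As $f$ ranges over the stated class, the function $\varphi(y)=(y-f'(y))/(1-\mu)$ ranges over $\Phi$. The method is then the loop (1), and its equilibrium output is the minimizer of $f$. By Theorem 1 and Lemma 3, it always converges exactly when $p\notin I$. ∎
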